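\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{point}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\D}{\mathsf D}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Fm}{F_{\mathrm{mid}}}
\newcommand{\Fh}{F_{\mathrm{high}}}
\newcommand{\Bin}{\mathrm{Bin}(n,\tfrac13)}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}

\title{An Exponential Improvement for Vector Trifference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

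\begin{abstract}
A code $\C\subseteq (S^2)^n$ is \emph{vector trifferent} if every three of its words are mutually orthogonal in some coordinate. Bhandari and Khetan introduced these codes as a geometric relaxation of Elias' trifference problem and proved that $|\C|\le(\sqrt2+o(1))(3/2)^n$. Della Fiore later reduced the leading constant to $1$. We show that the base $3/2$ is itself not optimal: there is an absolute constant $c>0$ such that, for all large $n$,
\[
|\C|\le (3/2-c)^n .
\]
The bound continues to hold, with the same $c$ for every $d$, when lines in $\R^3$ are replaced by $d$-dimensional subspaces of $\R^{3d}$. Ternary trifferent codes are a special case. The proof attaches a positive operator to the code and shows that, near Elias' bound, this operator has a gap in its level decomposition. The gap lets us estimate a weighted count of triples of codewords in two incompatible ways.
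\end{abstract}

\section{Introduction}

This paper concerns the exponential growth rate of the following codes and of their geometric relatives.

\begin{definition}[Trifferent Codes]
A set $\C\subseteq\{0,1,2\}^n$ is \emph{trifferent} if any three distinct words of $\C$ take three different values in some coordinate.
\end{definition}

Elias \cite{Elias} met these codes in the study of zero-error list decoding and showed that $|\C|\le 2(3/2)^n$. For the analogous problem over $k\ge4$ symbols, Fredman and Koml\'os \cite{FK} improved the corresponding elementary bound exponentially. The ternary case has been harder. Computations at small lengths lowered the constant \cite{DGP,Kurz}, and Bhandari and Khetan saved a factor $n^{2/5}$ \cite{BK24} and then $n^{1/2}$ \cite{BK26}. Exponential savings are known for linear codes \cite{PZ,BDGP}. In the other direction, the construction of K\"orner and Marton \cite{KM} was recently improved in \cite{HSG,YZ,BK26}, and there are now codes of size $\Omega(1.162579^n)$.

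In search of new methods, Bhandari and Khetan \cite{BK25} replaced the three symbols by the unit sphere $S^2\subseteq\R^3$.

\begin{definition}[Vector Trifferent Codes]
A set $\C\subseteq(S^2)^n$ is \emph{vector trifferent} if for any three distinct $x,y,z\in\C$ there is an $i\in[n]$ at which $x_i,y_i,z_i$ form an orthonormal basis.
\end{definition}

They proved that $|\C|\le(\sqrt2+o(1))(3/2)^n$, and asked whether the constant can be lowered and whether a polynomial factor can be saved. Della Fiore \cite{DF} obtained $(1+o(1))(3/2)^n$. There are two obstacles to going further.

\begin{enumerate}
\item Bounds for ternary codes do not transfer to the sphere. Its orthogonality graph has chromatic number four \cite{GZ}, and coloring with four symbols leads only to a bound of order $2^n$. Pruning to a subset of $S^2$ with no orthonormal basis cannot beat the base $3/2$ either; see \cite{BK25}.
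\item The proofs in \cite{BK25,DF} compare a packing inequality for pairs of codewords with a lower bound on the same sum over pairs. At size $(3/2)^n$ the two sides agree up to a constant factor, so an exponential saving needs information of another kind.
\end{enumerate}

Our main result is such a saving.

\begin{theorem}[Main Result]\label{thm:main}
There are absolute constants $c>0$ and $n_0$ such that every vector trifferent code $\C$ of block length $n\ge n_0$ satisfies
\[
|\C|\le\left(\tfrac32-c\right)^n .
\]
\end{theorem}

The proof is by contradiction, and we do not obtain a numerical value for $c$. It works directly with the geometry and uses no reduction to a finite alphabet.

\begin{point}\textbf{Proof overview.}
The motivation is easiest to see for a ternary code with about $(3/2)^n$ words. Leave a set $R$ of $r$ coordinates free, forbid one symbol in each of the others, and call the resulting product set a \emph{cell}. An average cell holds about $(3/2)^r$ codewords. However, a cell that holds two codewords agreeing on $R$ holds no third one. If pairs were distributed as in a random code, a fraction $(3/4)^r$ of the cells would be of this kind. If the occupancy of a cell had Poisson variance, Chebyshev's inequality would allow a fraction of only $(2/3)^r$.

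An arbitrary code need not have either property, and on the sphere there are no cells. We use instead an operator $F$, the average over the code of certain tensor products of projections, and proceed in three steps.
\begin{enumerate}
\item \textbf{A gap.} We split $F$ into levels according to the number of coordinates on which a term acts. If $|\C|$ is close to $(3/2)^n$, the levels between $0.13n$ and $0.32n$ are negligible. Moreover, the low levels of $F$ can be substituted for a codeword in sums over distinct codewords.
\item \textbf{An upper bound for a count of triples.} We define a weighted count $Z(\varepsilon,\eta)$ of triples of distinct codewords. The parameter $\varepsilon$ plays the role of $r/n$, and $\eta$ is the weight of a coordinate in which the triple is orthogonal. Thus $Z(\varepsilon,0)=0$. The high levels of $F$ contribute an error controlled by Cauchy--Schwarz. The low levels contribute a positive semidefinite form, which changes little with $\eta$. Hence $Z(\varepsilon,\eta)$ is small for small $\eta>0$.
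\item \textbf{A lower bound for the same count.} For $\eta>0$ we bound $Z(\varepsilon,\eta)$ from below using positivity and the symmetry among the three words.
\end{enumerate}
Let $\alpha$ be the largest fraction of non-orthogonal coordinates that occurs among pairs of significant weight. The two bounds give $(1+\alpha)/2\le\sqrt{1.02\,\alpha}$. A packing argument gives $\alpha\le2/3$, and the two inequalities are incompatible.

The orthogonal subspaces attached to pairs of codewords come from \cite{BK25}, and the orthogonality around a fixed codeword is an operator form of the centered packing in \cite{DF}. Boxes with two codewords are compared with empty boxes, at the polynomial scale, in \cite{BK26}. The decomposition into levels is that of Efron and Stein \cite{ES}, in its form for operators \cite{MO}; the norms of the levels play the role of Delsarte's dual distance distribution \cite{Del}.
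\end{point}

\subsection*{Subspace trifferent codes}

Only the line spanned by a unit vector matters in Theorem~\ref{thm:main}, and the proof applies equally to subspaces of higher dimension.

\begin{definition}[Subspace Trifferent Codes]
Let $\mathrm{Gr}_d$ be the set of $d$-dimensional subspaces of $\R^{3d}$. A set $\C\subseteq(\mathrm{Gr}_d)^n$ is \emph{subspace trifferent} if for any three distinct $x,y,z\in\C$ there is an $i\in[n]$ at which $x_i,y_i,z_i$ are mutually orthogonal.
\end{definition}

\begin{theorem}[Upper Bound for Subspace Trifferent Codes]\label{thm:sub}
There are absolute constants $c>0$ and $n_0$ such that, for all $d\ge1$ and $n\ge n_0$, every subspace trifferent code $\C\subseteq(\mathrm{Gr}_d)^n$ satisfies $|\C|\le(3/2-c)^n$.
\end{theorem}

In a vector trifferent code with at least three words, distinct words span distinct sequences of lines. So Theorem~\ref{thm:main} is the case $d=1$. The case $d=2$ covers unit vectors in $\mathbb C^3$. Consequences for discrete channels are recorded in Section~\ref{sec:discrete}.

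\begin{point}\textbf{Discussion \& Open Questions.}
The optimal base for vector trifferent codes is now known to lie in the interval $[1.162579,\,3/2)$.
\begin{quote}
\emph{Q1. Can the method be made to give a numerically substantial value of $c$?}
\end{quote}
The theorem leaves open whether the extra freedom of the sphere helps at all; compare \cite[Q2]{BK25}.
\begin{quote}
\emph{Q2. Do ternary, vector and subspace trifferent codes have the same optimal base?}
\end{quote}
Finally, the margin between $3/4$ and $2/3$ in the overview is specific to triples.
\begin{quote}
\emph{Q3. Fix $\ell\ge4$, and require only that any $\ell$ codewords contain an orthonormal basis in some coordinate. Is the optimal base on the sphere still less than $3/2$?}
\end{quote}
\end{point}

\section{Technical Preliminaries}

\begin{point}\textbf{Notation.}
We write $\tau$ for the trace divided by the dimension, $\|X\|_2^2=\tau(X^*X)$, and $\|X\|_\op$ for the operator norm. For real symmetric $X,Y,Z$, the number $\tau(XYZ)$ does not depend on the order of the factors. For $u\in\mathrm{Gr}_d$, let $Q_u$ be the orthogonal projection onto $u$, and put
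\[
P_u=\tfrac32(\Id-Q_u),\qquad t(u,v)=3\tau(Q_uQ_v)\in[0,1].
\]
Then $\tau(P_u)=1$ and $P_u^2=\frac32P_u$, and $t(u,v)=0$ exactly when $u\perp v$. For $d=1$, $t$ is the squared inner product of unit vectors.

Throughout, $\C\subseteq(\mathrm{Gr}_d)^n$ is a finite subspace trifferent code, and
\[
N=|\C|,\qquad M=(3/2)^n/N,\qquad P_x=\bigotimes_{i=1}^nP_{x_i},\qquad F=\E_xP_x ,
\]
where $\E_x$ is the average over $\C$. We write $\E'$ for $N^{-2}\sum_{z\ne y}$, the sum being over ordered pairs of distinct codewords. For such a pair let
\begin{gather*}
A(z,y)=\{i:t(z_i,y_i)>0\},\qquad a=a(z,y)=|A(z,y)|,\\
W=W(z,y)=\prod_{i=1}^n\tfrac34\bigl(1+t(z_i,y_i)\bigr),\qquad \widehat W=(3/4)^n2^{a}\ge W .
\end{gather*}

Splitting each tensor factor into scalar and traceless matrices writes any operator on $(\R^{3d})^{\otimes n}$ as an orthogonal sum $X=\sum_{U\subseteq[n]}X_U$, where $X_U$ is traceless in the coordinates of $U$ and scalar in the others. The \emph{level $j$} part of $X$ is $X_j=\sum_{|U|=j}X_U$. For a function $h$ on $\{0,\dots,n\}$, a complex number $w$ and a set $I\subseteq[n]$, put
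\[
hX=\sum_jh(j)X_j,\qquad T_wX=\sum_je^{wj}X_j,\qquad \D_IX=\sum_{U\cap I=\emptyset}X_U .
\]
These maps commute. The map $\D_I$ replaces each factor $X_i$ with $i\in I$ by $\tau(X_i)\Id$. It preserves positive semidefiniteness, fixes $\Id$, and does not increase $\|\cdot\|_2$.
\end{point}

We begin with the geometry of a single coordinate. Let $\omega(0)=0$ and $\omega(t)=2t-1$ for $t>0$.

\begin{lemma}[Three Subspaces]\label{lem:local}
For $x,y,z\in\mathrm{Gr}_d$, put $t_1=t(z,y)$, $t_2=t(z,x)$, $t_3=t(y,x)$, $s=3\tau(Q_zQ_yQ_x)$ and $\kappa=t_1+t_2+t_3-s$.
\begin{enumerate}
\item[(a)] $\tau(P_zP_y)=\frac34(1+t_1)$ and $\tau(P_zP_yP_x)=\frac98\kappa$. If $x,y,z$ are mutually orthogonal, then $P_x,P_y,P_z$ commute and their product is $0$.
\item[(b)] $\max(t_1,t_2,t_3)\le\kappa\le2$.
\item[(c)] $3t_1+3t_2+2t_3\ge\kappa\,\bigl(2+\omega(t_1)+\omega(t_2)\bigr)$.
\end{enumerate}
\end{lemma}

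\begin{proof}
Part (a) follows by expanding, and from $Q_x+Q_y+Q_z=\Id$ in the orthogonal case.

Cauchy--Schwarz applied to $s=3\tau\bigl((Q_zQ_y)(Q_xQ_z)\bigr)$ gives $|s|\le\sqrt{t_1t_2}\le(t_1+t_2)/2$. Hence $\kappa\ge t_3$, and likewise $\kappa\ge t_1,t_2$. Writing $\Pi=\Id-Q$, we have $\kappa=3\tau(\Pi_z\Pi_y\Pi_x)\le3\tau(\Pi_z)=2$. This proves (b).

Part (c) is equivalent to
\[
t_1+t_2+2s\ge\kappa\,\bigl(\omega(t_1)+\omega(t_2)\bigr),
\]
and the left side is nonnegative by the bound on $|s|$. If $t_1=0$, then $s=0$ and $\kappa=3\tau(Q_x(Q_z+Q_y))\le1$, so the inequality follows from $\omega(t_2)\le t_2$. The case $t_2=0$ is the same. Otherwise put $u_j=1-t_j$. Then
\[
s=1-u_1-u_2+3\tau(Q_z\Pi_y\Pi_xQ_z)\ge1-u_1-u_2-\sqrt{u_1u_2}\ge1-\tfrac32(u_1+u_2).
\]
So the left side is at least $4-4(u_1+u_2)=2(\omega(t_1)+\omega(t_2))$. Since it is also nonnegative and $0\le\kappa\le2$, we are done.
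\end{proof}

In particular $W(z,y)=\tau(P_zP_y)$. The next lemma, for $p=0$, is the packing inequality of \cite{BK25}.

\begin{lemma}[Packing with Erased Coordinates]\label{lem:pack}
For $0\le p\le\frac12$,
\[
\E'\Bigl[\widehat W\exp\bigl(p(\tfrac32a-n)\bigr)\Bigr]\le2M^2e^{p^2n}.
\]
In particular $\E'W\le2M^2$, and for $\frac23<\alpha\le1$,
\begin{equation}\label{eq:close}
\E'\bigl[W\,\one[a\ge\alpha n]\bigr]\le2M^2\exp\bigl(-(\tfrac32\alpha-1)^2n/4\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Fix $R\subseteq[n]$. To a pair with $R\subseteq A(z,y)$ attach the subspace $E_{z,y}=\bigotimes_{i\notin R}E_i$, where $E_i=z_i^\perp$ if $i\in A(z,y)$ and $E_i=(z_i+y_i)^\perp$ otherwise.

Suppose $\{z,y\}\ne\{z',y'\}$. If $z'\notin\{z,y\}$, take a coordinate $i$ at which $z,y,z'$ are mutually orthogonal. Then $i\notin R$, the factor of $E_{z,y}$ there is $z'_i$, and the factor of $E_{z',y'}$ is orthogonal to $z'_i$. If $z'\in\{z,y\}$, take a coordinate $i$ at which $z,y,y'$ are mutually orthogonal. Again $i\notin R$, and now the two factors are $y'_i$ and $(z'_i+y'_i)^\perp$. In both cases $E_{z,y}\perp E_{z',y'}$.

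Comparing dimensions, and allowing for the two orders of a pair, we get
\[
\sum_{z\ne y}2^{a}(3/2)^{|R|}\,\one[R\subseteq A(z,y)]\le2\cdot3^n .
\]
Now put each coordinate in $R$ independently with probability $p$. The mean of $(3/2)^{|R|}\one[R\subseteq A(z,y)]$ is
\[
(1-p)^{n-a}(1+p/2)^a\ge\exp\bigl(p(\tfrac32a-n)-p^2n\bigr).
\]
Multiplying by $(3/4)^nN^{-2}$ gives the first claim. For \eqref{eq:close}, take $p=(\frac32\alpha-1)/2$.
\end{proof}

\begin{lemma}\label{lem:op}
For every $I\subseteq[n]$ we have $\|\D_IF\|_\op\le2M$. Also $\|F\|_2^2\le2M$.
\end{lemma}

\begin{proof}
Let $\Pi_x=(2/3)^nP_x$, an orthogonal projection, and let $X=\sum_x\Pi_x$. Then $X^2-X$ is the sum, over unordered pairs, of the symmetric operators $\Pi_z\Pi_y+\Pi_y\Pi_z$, each of norm at most $2$.

If $\{z,y\}\ne\{z',y'\}$, then $\Pi_z\Pi_y\Pi_{z'}\Pi_{y'}=0$. This follows from Lemma~\ref{lem:local}(a), applied to $z,y,z'$ if $z'\notin\{z,y\}$, and to $z,y,y'$ otherwise. So the summands have orthogonal ranges, $\|X^2-X\|_\op\le2$, and $\|X\|_\op\le2$. Hence $0\preceq F=MX\preceq2M\,\Id$. Both claims follow, the second because $\tau(F)=1$.
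\end{proof}

The last lemma shows that orthogonality survives the loss of a few coordinates, at a cost independent of $d$.

\begin{lemma}\label{lem:orth}
Let $S\subseteq[n]$, and let $v_{z,y}$ be vectors, indexed by ordered pairs of distinct codewords, in a space with a positive semidefinite Hermitian form. Suppose that $\langle v_{z,y},v_{z',y'}\rangle=0$ whenever $z$, $y$ and one of $z',y'$ are mutually orthogonal at a coordinate outside $S$. Then
\[
\Bigl\|\sum_{z\ne y}v_{z,y}\Bigr\|^2\le2\cdot8^{|S|}\sum_{z\ne y}\|v_{z,y}\|^2 .
\]
\end{lemma}

\begin{proof}
For each $i\in S$, color the finitely many subspaces mentioned below with independent fair bits. Call $(z,y)$ \emph{good} if, for every $i\in S$, both $z_i$ and $y_i$ have color $0$ and, in case $z_i\perp y_i$, the subspace $(z_i+y_i)^\perp$ has color $1$. This has probability $q_{z,y}\ge8^{-|S|}$.

If $(z,y)$ and $(z',y')$ are good, then neither $z'$ nor $y'$ completes $z,y$ to an orthogonal triple at a coordinate of $S$. So the vectors of good pairs are orthogonal unless the pairs are equal as sets. The sum in the lemma is the expectation of $\sum_{\text{good}}v_{z,y}/q_{z,y}$. By Jensen's inequality its squared norm is at most $2\sum\|v_{z,y}\|^2/q_{z,y}$.
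\end{proof}

\section{The Levels of a Code Near Elias' Bound}\label{sec:gap}

Suppose that Theorem~\ref{thm:sub} is false. Then there is a sequence of finite codes, with $n\to\infty$ and $d$ arbitrary, for which
\begin{equation}\label{eq:assume}
M\le e^{o(n)} .
\end{equation}
We fix such a sequence in this section and the next. Statements are meant for all sufficiently large $n$ in the sequence, and the constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. We write
\[
F=G+\Fm+\Fh,
\]
where $G$ consists of the levels $j\le0.13n$, and $\Fh$ of the levels $j>0.32n$.

The basic estimate says that pairs of distinct codewords reach only low levels.

\begin{proposition}\label{prop:growth}
There is an absolute constant $B\ge1$ with the following property. Let $I_1,I_2\subseteq[n]$ and $I=I_1\cup I_2$. Let $H$ be real symmetric with all its levels at most $\sigma n$, where $0\le\sigma\le1$. If $0\le u=\re w\le\frac12$, then
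\[
\bigl|\E'\,\tau(\D_{I_1}P_z\cdot T_w\D_{I_2}P_y\cdot H)\bigr|
\le B^{|I|+1}M^2\|H\|_2\exp\Bigl(n\bigl[(\tfrac19+\tfrac43\sigma)u+B|w|^2\bigr]\Bigr).
\]
\end{proposition}

\begin{proof}
For $z\in\C$, consider the positive semidefinite form
\[
\langle X,Y\rangle_z=\tau(X^*\cdot\D_{I_1}P_z\cdot Y)
\]
on complex matrices. The quantity to be bounded is $\E_z\langle H,V_z\rangle_z$, where $V_z=N^{-1}\sum_{y\ne z}T_w\D_{I_2}P_y$. By Lemma~\ref{lem:op},
\begin{equation}\label{eq:Hz}
\E_z\|H\|_z^2=\tau(H\cdot\D_{I_1}F\cdot H)\le2M\|H\|_2^2 .
\end{equation}

The form is a tensor product of forms on the coordinates, and in each coordinate $\Id$ is a unit vector. Splitting each factor into the span of $\Id$ and its orthogonal complement defines a second grading of the operators, which we call the \emph{$z$-grade}. Since $H$ is a sum of operators that each act on at most $\sigma n$ coordinates, its $z$-grades are at most $\sigma n$.

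Put $\rho=e^w$ and $\gamma=(4-\rho)/(3\rho)$, and let $\Gamma$ multiply $z$-grade $j$ by $\gamma^j$. We have
\[
\max(1,|\gamma|^{-1})\le\frac{3e^u}{4-e^u}=\exp\bigl(\tfrac43u+O(u^2)\bigr).
\]
As different $z$-grades are orthogonal, it follows that
\begin{equation}\label{eq:grade}
|\langle H,V_z\rangle_z|\le\exp\bigl(\tfrac43\sigma un+O(u^2n)\bigr)\,\|H\|_z\,\|\Gamma V_z\|_z .
\end{equation}

The operator $v_{z,y}=\Gamma T_w\D_{I_2}P_y$ is a tensor product. Its factors at the coordinates of $I$ have norm $O(1)$, because $|\rho|,|\gamma|\le2$. Let $i\notin I$, and put $t=t(z_i,y_i)$ and $\nu=\rho-1$. The component of $P_{y_i}$ along $\Id$ is $m=\frac34(1+t)$, so the $i$th factor of $v_{z,y}$ is
\begin{equation}\label{eq:factor}
(1-\rho+\rho m)\Id+\gamma\rho\,(P_{y_i}-m\Id)=(1-\nu/3)P_{y_i}+\nu t\,\Id .
\end{equation}
Now $\|P_{y_i}\|_z^2=\frac32m$. Also $\nu=w+O(|w|^2)$ and $\nu=O(|w|)$, uniformly in the strip $0\le u\le\frac12$. So the squared norm of \eqref{eq:factor} is
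\[
\tfrac98(1+t)\Bigl(1+\tfrac23(2t-1)u+O(|w|^2)\Bigr).
\]
This is at most $\frac98\exp(-\frac23u+O(|w|^2))$ if $t=0$, and at most $\frac94\exp(\frac23u+O(|w|^2))$ if $t>0$. Therefore
\[
\|v_{z,y}\|_z^2\le e^{O(|I|)}(3/2)^n\,\widehat W\exp\bigl(\tfrac23u(2a-n)+O(|w|^2n)\bigr).
\]

Our choice of $\gamma$ makes \eqref{eq:factor} a multiple of $P_{y_i}$ when $t=0$. Hence, by Lemma~\ref{lem:local}(a), $\langle v_{z,y},v_{z,y'}\rangle_z=0$ whenever $z,y,y'$ are mutually orthogonal at a coordinate outside $I$. Apply Lemma~\ref{lem:orth} for each fixed $z$, giving the zero vector to pairs with a different first word. This yields
\[
\E_z\|\Gamma V_z\|_z^2\le2e^{O(|I|)}M\;\E'\Bigl[\widehat W\exp\bigl(\tfrac23u(2a-n)+O(|w|^2n)\bigr)\Bigr].
\]
Since $\frac23u(2a-n)=\frac29un+\frac89u(\frac32a-n)$, Lemma~\ref{lem:pack} with $p=\frac89u$ bounds the right side by
\[
4e^{O(|I|)}M^3\exp\bigl(\tfrac29un+O(|w|^2n)\bigr).
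\]
Combining this with \eqref{eq:Hz} and \eqref{eq:grade}, by Cauchy--Schwarz over $z$, proves the proposition.
\end{proof}

We turn this into a statement about levels by means of a smooth cutoff. With $\xi$ a standard Gaussian, let
\[
h_\beta(j)=\Pr\bigl[\,j+2\sqrt{Bn}\,\xi>\beta n\,\bigr].
\]
Then $|h_\beta(j)-\one[j>\beta n]|\le\exp(-(j-\beta n)^2/(8Bn))$. Together with the Chernoff bound, this gives
\begin{equation}\label{eq:bin}
\E\,(1-h_\beta)(\Bin)\le e^{-\Omega(n)}\qquad\text{for }\beta\le0.325 .
\end{equation}

\begin{corollary}\label{cor:high}
In the setting of Proposition~\ref{prop:growth}, suppose that $\frac19+\frac43\sigma+0.005\le\beta\le1$. Then
\[
\bigl|\E'\,\tau(\D_{I_1}P_z\cdot h_\beta\D_{I_2}P_y\cdot H)\bigr|\le B^{|I|}e^{-\Omega(n)}\|H\|_2 .
\]
\end{corollary}

\begin{proof}
For every $u>0$, Laplace inversion gives
\[
h_\beta(j)=\frac1{2\pi \mathrm i}\int_{\re w=u}\exp\bigl(w(j-\beta n)+2Bnw^2\bigr)\frac{dw}w .
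\]
Thus $h_\beta$ is an integral of the maps $T_w$. Write $w=u+\mathrm iv$. By Proposition~\ref{prop:growth}, the left side of the corollary is at most
\[
B^{|I|+1}M^2\|H\|_2\,\exp\bigl(n(-0.005u+3Bu^2)\bigr)\cdot\frac1{2\pi u}\int_\R e^{-Bnv^2}\,dv .
\]
Take $u=0.001/B$ and use \eqref{eq:assume}.
\end{proof}

\begin{proposition}[The Gap]\label{prop:gap}
$\|\Fm\|_2\le e^{-\Omega(n)}$.
\end{proposition}

\begin{proof}
Let $h=h_{0.12}-h_{0.325}$. This function is nonnegative, and it is at least $\frac12$ on $[0.13n,0.32n]$. Hence
\[
\tfrac12\|\Fm\|_2^2\le\tau(F\cdot hF)=\E'\,\tau(P_z\cdot hP_y)+N^{-1}\E_z\tau(P_z\cdot hP_z).
\]
The first term is at most $e^{-\Omega(n)}$ by Corollary~\ref{cor:high} with $H=\Id$ and $\sigma=0$. The level $j$ part of $P_z$ has squared norm $\binom nj2^{-j}$. So the second term equals $M\,\E\,h(\Bin)$, which is at most $e^{-\Omega(n)}$ by \eqref{eq:bin}.
\end{proof}

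\begin{proposition}[Replacing a Codeword by $G$]\label{prop:replace}
Let $I_1,I_2\subseteq[n]$ and $I=I_1\cup I_2$, and let $H$ be real symmetric with all its levels at most $0.13n$. Then
\[
\bigl|\E'\,\tau(\D_{I_1}P_z\cdot\D_{I_2}P_y\cdot H)-\tau(\D_{I_1}F\cdot\D_{I_2}G\cdot H)\bigr|\le(2B)^{|I|}e^{-\Omega(n)}\|H\|_2 .
\]
In particular, $\E'W\ge1-o(1)$.
\end{proposition}

\begin{proof}
Let $f=1-h_{0.3}$. Since $\frac19+\frac43\cdot0.13<0.285$, Corollary~\ref{cor:high} lets us replace $P_y$ by $fP_y$, with an admissible error. The resulting expression equals
\[
\tau(\D_{I_1}F\cdot\D_{I_2}fF\cdot H)-N^{-1}\E_z\langle H,f\D_{I_2}P_z\rangle_z .
\]
The function $f$ is exponentially close to $1$ on the levels of $G$, and to $0$ on those of $\Fh$. So Lemma~\ref{lem:op} and Proposition~\ref{prop:gap} give $\|fF-G\|_2\le e^{-\Omega(n)}$. As $\|\D_{I_1}F\|_\op\le2M$, we may replace $fF$ by $G$ in the first term.

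For the second term, note that $P_{z_i}-\Id$ has norm $\frac12$ in the $i$th factor of $\langle\cdot,\cdot\rangle_z$ when $i\notin I_1$, and norm at most $1$ otherwise. By the triangle inequality,
\[
\|f\D_{I_2}P_z\|_z\le\sum_{U\subseteq[n]}f(|U|)\,2^{|I|-|U|}=2^{|I|}(3/2)^n\,\E f(\Bin).
\]
By \eqref{eq:Hz} and \eqref{eq:bin}, the second term is at most $2^{|I|}e^{-\Omega(n)}\|H\|_2$ in absolute value.

For the last claim take $I=\emptyset$ and $H=\Id$, and use $\tau(FG)=\|G\|_2^2\ge\tau(G)^2=1$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:sub}}\label{sec:proof}

For real symmetric matrices on $\R^{3d}$, put $\theta(X,Y)=\frac43\tau(XY)-\tau(X)\tau(Y)$, so that $\theta(P_u,P_v)=t(u,v)$. For $0\le\eta\le\varepsilon$, define the trilinear form
\begin{equation}\label{eq:K}
K(X,Y,Z)=\tau(XYZ)+\tfrac94\varepsilon\,\theta(X,Y)\tau(Z)+\eta\,\tau(X)\tau(Y)\tau(Z).
\end{equation}
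In the notation of Lemma~\ref{lem:local}, its value on the operators of three subspaces $z,y,x$ is
\begin{equation}\label{eq:Kvalue}
K(P_z,P_y,P_x)=\tfrac98\kappa+\tfrac94\varepsilon t_1+\eta\ \ge\ 0 .
\end{equation}
The tensor power $K^{\otimes n}$ is defined on the span of the tensor products of symmetric matrices, which contains $F$ and each of its levels. We compare the two quantities
\[
Z(\varepsilon,\eta)=N^{-3}\sum_{z,y,x\text{ distinct}}K^{\otimes n}(P_z,P_y,P_x),
\qquad
L(\varepsilon,\eta)=K^{\otimes n}(G,G,F).
\]
The value \eqref{eq:Kvalue} equals $\eta$ on a mutually orthogonal triple, so trifference gives
\begin{equation}\label{eq:zero}
Z(\varepsilon,0)=0 .
\end{equation}
Finally, let
\[
W_k=\E'\bigl[W\,\one[a=k]\bigr],\qquad
\Delta(\varepsilon)=\max_{0\le k\le n}\sqrt{W_k}\,\exp\bigl(\varepsilon\sqrt{1.02\,kn}\bigr).
\]
Since $\E'W\ge1-o(1)$, we have $\Delta(\varepsilon)\ge e^{-o(n)}$. Below, $\varepsilon$ and $\eta$ are fixed as $n\to\infty$.

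\begin{proposition}\label{prop:approx}
There is an absolute constant $\varepsilon_0\in(0,\frac12]$ such that, for $0\le\eta\le\varepsilon\le\varepsilon_0$,
\[
|Z(\varepsilon,\eta)-L(\varepsilon,\eta)|\le e^{4\eta n+o(n)}\Delta(\varepsilon).
\]
\end{proposition}

\begin{proof}
Summing over all $x$ and then removing the terms $x=z$ and $x=y$ gives
\[
Z(\varepsilon,\eta)=\E'K^{\otimes n}(P_z,P_y,G+\Fm+\Fh)-\tfrac2N\,\E'K^{\otimes n}(P_z,P_y,P_z).
\]
We treat the pieces in turn.

\medskip
\emph{The low and middle levels.} Substituting the definition of $\theta$ in \eqref{eq:K} and expanding,
\[
K^{\otimes n}=\sum_{I\subseteq J}(3\varepsilon)^{|J\setminus I|}(\eta-\tfrac94\varepsilon)^{|I|}\Lambda_{I,J},
\qquad
\Lambda_{I,J}(X,Y,Z)=\tau(\D_IX\cdot\D_IY\cdot\D_JZ).
\]
Fix $\Lambda=\Lambda_{I,J}$, and write $\approx$ for equality up to $(2B)^{|J|}e^{-\Omega(n)}$. Recall that $\|G\|_2^2\le2M$. Proposition~\ref{prop:replace} with $H=\D_JG$ gives
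\[
\E'\Lambda(P_z,P_y,G)\approx\Lambda(F,G,G).
\]
Next apply it with $H=\D_IG$, once with $(I_1,I_2)=(I,J)$ and once with $(I_1,I_2)=(J,I)$. As the order of symmetric factors in a triple trace is immaterial, this gives
\[
\Lambda(F,G,G)\approx\E'\Lambda(P_z,G,P_y)\approx\Lambda(G,G,F).
\]
For the middle levels, observe that
\[
\E'[\D_IP_z\cdot\D_IP_y]=(\D_IF)^2-N^{-1}(3/2)^{n-|I|}\,\D_IF
\]
has operator norm at most $6M^2$. So $\E'\Lambda(P_z,P_y,\Fm)\approx0$ by Proposition~\ref{prop:gap}. Summing over $I\subseteq J$, we obtain
\[
\bigl|\E'K^{\otimes n}(P_z,P_y,G+\Fm)-L(\varepsilon,\eta)\bigr|\le(1+12B\varepsilon)^ne^{-\Omega(n)} .
\]
This is exponentially small if $\varepsilon_0$ is small enough.

\medskip
\emph{The high levels.} This time expand \eqref{eq:K} as it stands. With $t_R=\prod_{i\in R}t(z_i,y_i)$,
\begin{equation}\label{eq:expand}
\E'K^{\otimes n}(P_z,P_y,\Fh)=\sum_{R\cap S=\emptyset}(\tfrac94\varepsilon)^{|R|}\eta^{|S|}\,\tau(\Phi_{R,S}\cdot\D_{R\cup S}\Fh),
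\end{equation}
where $\Phi_{R,S}=\E'v_{z,y}$ and $v_{z,y}=t_R\,\D_{R\cup S}P_z\cdot\D_{R\cup S}P_y$.

These operators satisfy the hypothesis of Lemma~\ref{lem:orth} for the trace inner product. Indeed, suppose that $z$, $y$ and one of $z',y'$ are mutually orthogonal at $i\notin S$. If $i\in R$, then $v_{z,y}=0$. Otherwise the inner product has the factor $\tau(P_{y_i}P_{z_i}P_{z'_i}P_{y'_i})$, which vanishes by Lemma~\ref{lem:local}(a) and cyclicity of the trace. Moreover,
\[
\|v_{z,y}\|_2^2=t_R^2\prod_{i\notin R\cup S}\tfrac94\cdot\tfrac34\bigl(1+t(z_i,y_i)\bigr)
\le(\tfrac94)^{n-|R|}(\tfrac23)^{|R|}(\tfrac43)^{|S|}\,W\,\one[R\subseteq A(z,y)],
\]
because $t^2\le\frac23\cdot\frac34(1+t)$ on $[0,1]$. Lemma~\ref{lem:orth} now gives, for each $S$ and $r$,
\[
\sum_{|R|=r}\|\Phi_{R,S}\|_2^2\le2M^2\,16^{|S|}\Bigl(\frac8{27}\Bigr)^r\sum_kW_k\frac{k^r}{r!}.
\]
On the other hand, a component of $\Fh$ at level $j$ survives $\D_R$ for $\binom{n-j}r$ sets $R$ of size $r$. Hence
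\[
\sum_{|R|=r}\|\D_{R\cup S}\Fh\|_2^2\le\sum_{j>0.32n}\binom{n-j}r\|F_j\|_2^2\le2M\,\frac{(0.68n)^r}{r!}.
\]
Apply Cauchy--Schwarz to each trace and then to the sum over $R$ of size $r$. Since $(\frac94)^2\cdot\frac8{27}\cdot0.68=1.02$, the absolute value of \eqref{eq:expand} is at most
\[
2M^{3/2}\sum_S(4\eta)^{|S|}\sum_k\sqrt{W_k}\sum_{r\ge0}\frac{\bigl(\varepsilon\sqrt{1.02\,kn}\bigr)^r}{r!}
\le e^{4\eta n+o(n)}\Delta(\varepsilon).
\]

\medskip
\emph{Repeated words.} In a coordinate with $t=t(z_i,y_i)$,
\[
K(P_{z_i},P_{y_i},P_{z_i})=\tfrac98(1+t)+\tfrac94\varepsilon t+\eta\le\tfrac32\cdot\tfrac34(1+t)\exp\bigl(\varepsilon\one[t>0]+\eta\bigr).
\]
So the term we removed is at most $2Me^{\eta n}\sum_kW_ke^{\varepsilon k}$. As $W_k\le2M^2$ and $k\le\sqrt{kn}$, this is at most $e^{\eta n+o(n)}\Delta(\varepsilon)$.
\end{proof}

\begin{proposition}[Upper Bound]\label{prop:upper}
For $0<\varepsilon\le\varepsilon_0$,
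\[
Z(\varepsilon,\varepsilon^3)\le e^{O(\varepsilon^2n)+o(n)}\Delta(\varepsilon).
\]
\end{proposition}

\begin{proof}
Fix $x\in\C$ and $i\in[n]$. Each of the three terms of $K(X,Y,P_{x_i})$ is a positive semidefinite symmetric form in $X,Y$. Also $\tau(X)^2\le3\theta(X,X)$, since $\tau(X)^2\le\tau(X^2)$. So the third term is at most $4\eta/(3\varepsilon)$ times the second in the positive semidefinite order. This order is preserved by tensor products of positive semidefinite forms. Evaluating at $(G,G)$ and averaging over $x$, we get
\[
L(\varepsilon,\eta)\le\Bigl(1+\frac{4\eta}{3\varepsilon}\Bigr)^nL(\varepsilon,0).
\]
By \eqref{eq:zero} and Proposition~\ref{prop:approx}, $L(\varepsilon,0)\le e^{o(n)}\Delta(\varepsilon)$. Now take $\eta=\varepsilon^3$ and apply Proposition~\ref{prop:approx} once more.
\end{proof}

\begin{proposition}[Lower Bound]\label{prop:lower}
Suppose that $\E'[W\,\one[a\ge\alpha n]]\ge e^{-o(n)}$ along a subsequence. Then along this subsequence, for fixed $\zeta>0$ and $0<\eta\le\varepsilon\le\frac12$,
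\[
Z(\varepsilon,\eta)\ge\exp\Bigl(\varepsilon n\,\frac{1+\alpha-2\zeta}2-2\varepsilon^2n-o(n)\Bigr).
\]
\end{proposition}

\begin{proof}
\emph{A family of pairs.} Let $\mathcal Y$ be the set of ordered pairs of distinct codewords with
\[
\alpha n\le a(z,y)\le0.7n\qquad\text{and}\qquad\sum_{i\in A(z,y)}\bigl(1-t(z_i,y_i)\bigr)\le\zeta n .
\]
The pairs with $a>0.7n$ have exponentially small total weight by \eqref{eq:close}. So do the pairs that violate the second condition, since they satisfy $W\le\widehat We^{-\zeta n/2}$ and $\E'\widehat W\le2M^2$. Hence
\begin{equation}\label{eq:Y}
\E'[W\one_{\mathcal Y}]\ge e^{-o(n)},\qquad\text{and}\qquad
\sum_i\omega\bigl(t(z_i,y_i)\bigr)\ge(\alpha-2\zeta)n\quad\text{on }\mathcal Y .
\end{equation}

\medskip
\emph{Symmetrization.} The quantity $\kappa$ is symmetric in the three words. So $Z(\varepsilon,\eta)$ is unchanged if, in all coordinates, $t_1$ is replaced in \eqref{eq:Kvalue} by $t_2$, or by $t_3$. Average these three expressions with weights $(\lambda_1,\lambda_2,\lambda_3)=(\frac38,\frac38,\frac14)$, and apply the weighted AM--GM inequality to each triple of codewords. This replaces the factor of a coordinate by
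\[
g=\prod_{j=1}^3\bigl(\tfrac98\kappa+\tfrac94\varepsilon t_j+\eta\bigr)^{\lambda_j}.
\]
Put $b=\frac14(2+\omega(t_1)+\omega(t_2))\le1$. We claim that
\[
g\ge e^{\varepsilon b-2\varepsilon^2}\bigl(\tfrac98\kappa+\tfrac\eta2\bigr).
\]
If $\kappa=0$, then $g=\eta$ and the claim follows from $e^\varepsilon\le2$. Otherwise $0\le t_j/\kappa\le1$ by Lemma~\ref{lem:local}(b). H\"older's inequality and $\log(1+s)\ge s-s^2/2$ for $s\ge0$ then give
\[
g\ge\tfrac98\kappa\prod_j\Bigl(1+\frac{2\varepsilon t_j}\kappa\Bigr)^{\lambda_j}+\eta
\ge\tfrac98\kappa\exp\Bigl(\varepsilon\,\frac{3t_1+3t_2+2t_3}{4\kappa}-2\varepsilon^2\Bigr)+\eta ,
\]
and the claim follows from Lemma~\ref{lem:local}(c).

Keep only the triples for which both $y$ and $x$ lie in $\mathcal Y_z=\{y:(z,y)\in\mathcal Y\}$. Writing $\kappa_i$ for the value of $\kappa$ in coordinate $i$, we get from \eqref{eq:Y} that
\begin{equation}\label{eq:sym}
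Z(\varepsilon,\eta)\ge\exp\Bigl(\varepsilon n\,\frac{1+\alpha-2\zeta}2-2\varepsilon^2n\Bigr)\cdot
N^{-3}\sum_z\sum_{\substack{y,x\in\mathcal Y_z\\y\ne x}}\ \prod_i\bigl(\tfrac98\kappa_i+\tfrac\eta2\bigr).
\end{equation}

\medskip
\emph{Positivity.} It remains to show that the normalized sum in \eqref{eq:sym} is at least $e^{-o(n)}$. Fix $z$, and put $m_i(y)=\tau(P_{z_i}P_{y_i})\in[\frac34,\frac32]$ and $\delta=\eta/5$. Define
\[
k_i(y,x)=(1-\delta)\,\tfrac98\kappa_i+\delta\,m_i(y)m_i(x),\qquad\text{so that}\qquad0\le k_i\le\tfrac98\kappa_i+\tfrac\eta2 .
\]
The kernel $\frac98\kappa_i-m_i(y)m_i(x)$ is the Gram matrix of the operators $P_{y_i}-m_i(y)\Id$ for the form $\tau(X^*P_{z_i}Y)$. So $k_i(y,x)-m_i(y)m_i(x)$ is positive semidefinite. By the Schur product theorem, so is $\prod_ik_i(y,x)-W(z,y)W(z,x)$. Summing over $y,x\in\mathcal Y_z$, with $y=x$ allowed, and using Jensen's inequality over $z$, we get
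\[
N^{-3}\sum_z\sum_{y,x\in\mathcal Y_z}\prod_ik_i(y,x)\ge\bigl(\E'[W\one_{\mathcal Y}]\bigr)^2\ge e^{-o(n)} .
\]
On the diagonal, $k_i(y,y)=\frac32(1-\delta)m_i(y)+\delta\,m_i(y)^2$. This is always at most $\frac32m_i(y)$, and it equals $\frac32(1-\delta/2)m_i(y)$ in the at least $0.3n$ coordinates where $z_i\perp y_i$. So the terms with $y=x$ contribute at most
\[
M\,(1-\delta/2)^{0.3n}\,\E'W\le2M^3(1-\delta/2)^{0.3n},
\]
which is exponentially small. Removing them leaves at least $e^{-o(n)}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sub}]
For the sequence of codes fixed in \eqref{eq:assume}, define
\[
\alpha^*=\sup\Bigl\{\alpha\in\R:\ \limsup_{n\to\infty}\tfrac1n\log\E'\bigl[W\,\one[a\ge\alpha n]\bigr]\ge0\Bigr\}.
\]
Then $\alpha^*\ge0$ by Proposition~\ref{prop:replace}, and $\alpha^*\le\frac23$ by \eqref{eq:close}.

Fix $\zeta>0$. By the definition of $\alpha^*$, there is a $\chi>0$ such that $W_k\le e^{-\chi n}$ for all $k\ge(\alpha^*+\zeta)n$ and all large $n$. For the other $k$ we have $W_k\le2M^2$. So for $0<\varepsilon\le\min(\varepsilon_0,\chi/3)$,
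\[
\Delta(\varepsilon)\le\exp\bigl(\varepsilon n\sqrt{1.02(\alpha^*+\zeta)}+o(n)\bigr).
\]
Again by the definition of $\alpha^*$, Proposition~\ref{prop:lower} applies with $\alpha=\alpha^*-\zeta$ along some subsequence. Compare it, for $\eta=\varepsilon^3$, with Proposition~\ref{prop:upper}. Taking logarithms, dividing by $\varepsilon n$ and letting $n\to\infty$, we obtain
\[
\frac{1+\alpha^*-3\zeta}2\le\sqrt{1.02(\alpha^*+\zeta)}+O(\varepsilon).
\]
Let $\varepsilon\to0$ and then $\zeta\to0$. This gives $(1+\alpha^*)^2\le4.08\,\alpha^*$. But $(1+\alpha)^2-4.08\,\alpha$ is decreasing on $[0,\frac23]$, and its value at $\frac23$ is $\frac{25}9-2.72>0$. This contradiction shows that no sequence satisfies \eqref{eq:assume}. Theorem~\ref{thm:sub} follows, and Theorem~\ref{thm:main} is its case $d=1$.
\end{proof}

\section{Consequences in the Discrete Setting}\label{sec:discrete}

A code is \emph{zero-error with list size two} for a discrete memoryless channel if no output word can be produced by three distinct codewords. Trifferent codes are exactly these codes for Elias' channel, in which each of three inputs can produce either of the other two symbols. Restricting Theorem~\ref{thm:sub} to coordinate subspaces gives a bound for a whole class of channels.

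\begin{corollary}
Consider a discrete memoryless channel in which every input can produce exactly two thirds of the outputs. Every zero-error code with list size two and block length $n\ge n_0$ has at most $(3/2-c)^n$ words, where $c$ and $n_0$ do not depend on the channel. In particular, this bound holds for trifferent codes in $\{0,1,2\}^n$.
\end{corollary}

\begin{proof}
Let the channel have $3d$ outputs. Send each input to the coordinate subspace of $\R^{3d}$ spanned by the $d$ outputs it cannot produce. Three inputs have no common output exactly when their three sets of excluded outputs cover all $3d$ outputs, that is, when the three subspaces are mutually orthogonal. Three words have no common output exactly when this happens in some coordinate. So a code with at least three words is mapped injectively to a subspace trifferent code, and Theorem~\ref{thm:sub} applies.
\end{proof}

\end{document}
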